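\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mth}{Main theorem}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\pp}{\mathbf{p}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\dep}{\operatorname{dep}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\zm}{\zeta^{\mathfrak m}}
\newcommand{\zmt}{\zeta^{\mathfrak m,t}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\fI}{\mathfrak{I}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}

\title{Multiple $q$-zeta values and motivic relations}
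\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The sum formula, the Ohno--Zagier relation and many other relations among multiple zeta values are limits of identities among multiple $q$-zeta values and their interpolations. We determine all relations that arise from such identities: a relation has a $q$-analogue if and only if it is motivic. More precisely, the algebra of multiple $q$-zeta values, taken modulo explicit terms that vanish at $q=1$, is the algebra of motivic multiple zeta values with one variable adjoined. Consequently Zagier's dimension formula and Hoffman's basis hold for these $q$-series modulo those terms, and the period conjecture for multiple zeta values is equivalent to the assertion that every relation has a $q$-analogue.
\end{abstract}

\tableofcontents

\section{Introduction/Main theorem}\label{Intro}

An index $\kk=(k_1,\ldots,k_l)$ of positive integers has weight $\wt(\kk)=k_1+\cdots+k_l$ and depth $\dep(\kk)=l$. It is admissible if it is empty or $k_1\geq2$. Put $[m]=(1-q^m)/(1-q)$. For admissible $\kk$, the multiple zeta value (MZV) and its $q$-analogue ($q$MZV) of Bradley \cite{B} and Zhao \cite{Z1} are
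\[
\zeta(\kk)=\sum_{m_1>\cdots>m_l\geq1}\prod_{i=1}^l\frac1{m_i^{k_i}},\qquad
\zeta_q(\kk)=\sum_{m_1>\cdots>m_l\geq1}\prod_{i=1}^l\frac{q^{(k_i-1)m_i}}{[m_i]^{k_i}}.
\]
The interpolated values of Yamamoto \cite{Y} and Wakabayashi \cite{W} ($t$-MZVs and $t$-$q$MZVs) are
\[
\zeta^t(\kk)={\sum_{\pp}}'\,t^{\,l-\dep(\pp)}\zeta(\pp),\qquad
\zeta_q^t(\kk)=\sum_{\pp}t^{\,l-\dep(\pp)}(1-q)^{\wt(\kk)-\wt(\pp)}\zeta_q(\pp).
\]
In the first sum each comma of $\kk$ is either kept or changed to ``$+$''. In the second it may also be changed to ``$-1+$''.

Many relations among MZVs have been lifted to these series. Bradley \cite{B} lifted the sum formula and Ohno's relation, and Okuda and Takeyama \cite{OT} lifted the relation of Ohno and Zagier \cite{OZ}. Li and Wakabayashi \cite{LW} unified a number of such results in one hypergeometric formula for sums of $t$-$q$MZVs. These works proceed one family at a time. In this paper we answer the general question: which relations among MZVs have a $q$-analogue?

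For this one has to admit all the usual models of $q$MZVs at once. An \emph{extended index} is a sequence $\kk=(k_1,\ldots,k_l)$ of non-negative integers that does not begin with $0$. Its weight is $\sum_i\max(k_i,1)$. We put
\[
Z_q(\kk)=\sum_{m_1>\cdots>m_l\geq1}\prod_{i=1}^lf_{k_i}(m_i),\qquad
f_0(m)=1-q,\quad f_k(m)=\frac{q^{km}}{[m]^k}\ \ (k\geq1).
\]
These are the extended Schlesinger--Zudilin values (see \cite{T1,Z2}). The factor $f_0(m)=1/[m]-q^m/[m]$ is the difference of two $q$-analogues of $1/m$. Let $\cZ_k$ be the $\Q$-span of the series $(1-q)^{k-\wt(\kk)}Z_q(\kk)$ with $\wt(\kk)\leq k$. It contains every sum $\sum\prod_iq^{a_im_i}/[m_i]^{k_i}$ of weight $k$ with integers $0\leq a_i\leq k_i$ and $a_1\geq1$.

We call an extended index \emph{null} if some entry $\geq2$ stands to the left of some entry $0$, and we define
\[
\cN_k=\operatorname{span}_\Q\{Z_q(\kk)\mid\kk\text{ null},\ \wt(\kk)=k\}+(1-q)\cZ_{k-1}.
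\]
A subspace of this kind was used by Takeyama \cite{T2}. Let $\cO\subset\Q(q)$ be the ring of rational functions without a pole at $q=1$. A function is \emph{negligible} if it is an $\cO$-linear combination of elements of the spaces $\cN_k$. Every term of such a combination tends to $0$ as $q\to1^-$ (Lemma~\ref{basic}).

We say that a relation $\sum c_\kk\zeta^t(\kk)=0$ \emph{has a $q$-analogue} if $\sum c_\kk\zeta_q^t(\kk)$ is negligible. For example, a $q$-analogue of $\zeta(4)=4\zeta(3,1)$ is supplied by
\begin{equation}\label{example}
Z_q(4)-4Z_q(3,1)=2Z_q(3,0)+(1-q)\bigl(4Z_q(2,1)+Z_q(2,0)\bigr).
\end{equation}
A null term cannot be avoided here (Remark~\ref{needed}).

Let $\cH=\bigoplus_k\cH_k$ be Brown's algebra of motivic MZVs $\zm(\kk)$ \cite{Br1}, in which $\zm(2)\neq0$. Define $\zmt(\kk)$ from $\zm$ as $\zeta^t(\kk)$ is defined from $\zeta$.

\begin{mth}
Let $t\in\Q$, and let $c_\kk\in\Q$ be given for finitely many admissible indices $\kk$. The following conditions are equivalent.
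\begin{itemize}
\item[\rm(a)] $\sum_\kk c_\kk\zmt(\kk)=0$ in $\cH$.
\item[\rm(b)] $\sum_{\wt(\kk)=k}c_\kk\zeta_q^t(\kk)\in\cN_k$ for every $k$.
\item[\rm(c)] $\sum_\kk c_\kk\zeta_q^t(\kk)$ is negligible.
\end{itemize}
Moreover, if $T$ is a variable of weight $1$, then $\zm(\kk)\mapsto\zeta_q(\kk)$ and $T\mapsto Z_q(1)$ define an isomorphism of graded algebras
\[
\cH[T]\ \cong\ \bigoplus_{k\geq0}\cZ_k/\cN_k .
\]
\end{mth}

The closest earlier results concern formal symbols subject to the harmonic product and duality. Bachmann, van Ittersum and Matthes \cite{BIM} and Burmester \cite{Bu} obtained the formal double shuffle algebra as the corresponding quotient. Bachmann and Burmester \cite{BB} recently constructed a coaction on the formal symbols. The main theorem concerns the series themselves, whose relations are not known to be the formal ones.

Letting $q\to1^-$ in (c) gives only a relation among real numbers. To prove (c)$\Rightarrow$(a) we let $q$ approach $1$ along a horocycle instead. We take this idea from Bachmann and Kanno \cite{BK}, who used it to show that multiple Eisenstein series with entries $\geq2$ are graded by weight. For (a)$\Rightarrow$(b) we use a $q$-analogue of the confluence relations of Hirose and Sato \cite{HS}, of the type introduced by Hirose \cite{H1}, and their link with the pentagon equation found by Furusho \cite{F3}. This implication also uses the recent proof of the Deligne--Drinfeld conjecture \cite{OAI,Wi,H2}. The implication (c)$\Rightarrow$(a) does not.

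Consequences of the main theorem are collected in \S\ref{Special}. In \S\ref{Gen} we determine the behaviour of the generating function of all $Z_q(\kk)$ along a horocycle and construct a motivic lift of the limit $q\to1$. In \S\ref{Diff} we derive the pentagon equation from a $q$-difference formula. The two parts are combined in \S\ref{Proof}.

\section{Special cases of main theorem}\label{Special}

\subsection{Identities among $t$-$q$MZVs}

\begin{cor}\label{poly}
Let $P(q,t;X_1,\ldots,X_n)$ be a polynomial in $t,X_1,\ldots,X_n$ over $\cO$, and let $\kk_1,\ldots,\kk_n$ be admissible. If $P(q,t;\zeta_q^t(\kk_1),\ldots,\zeta_q^t(\kk_n))=0$, then
\[
P(1,t;\zmt(\kk_1),\ldots,\zmt(\kk_n))=0\quad\text{in }\cH[t].
\]
\end{cor}

\begin{proof}
It suffices to treat each $t\in\Q$. Write each monomial in the $\zmt(\kk_i)$ as a linear combination of motivic MZVs of the same weight $k$. By the isomorphism in the main theorem, the same formula holds for the $q$-values modulo $\cN_k$. Now apply (c)$\Rightarrow$(a).
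\end{proof}

Thus an identity obtained from basic hypergeometric series, such as the sum formulas of \cite{LW}, always has a motivic limit. The limit therefore holds in every realization of $\cH$, for instance for $p$-adic MZVs.

\subsection{Dimension formula and Hoffman's basis}

Define $d_k$ by $\sum_kd_kX^k=1/(1-X^2-X^3)$. Zagier conjectured that the MZVs of weight $k$ span a space of dimension $d_k$. Brown \cite{Br1} proved that the $d_k$ elements $\zm(\kk)$ of weight $k$ with entries in $\{2,3\}$ form a basis of $\cH_k$. The main theorem transfers this to $q$-series.

\begin{cor}
For every $t\in\Q$, the $t$-$q$MZVs of weight $k$ span a subspace of dimension $d_k$ in $\cZ_k/\cN_k$. The $\zeta_q(\kk)$ of weight $k$ with entries in $\{2,3\}$ form a basis of it. Furthermore $\dim\cZ_k/\cN_k=d_0+d_1+\cdots+d_k$.
\end{cor}

\subsection{The period conjecture}

The period conjecture for MZVs states that the map $\cH\to\mathbb R$, $\zm(\kk)\mapsto\zeta(\kk)$, is injective. We do not prove it, but the main theorem turns it into a statement in which motives do not occur.

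\begin{cor}
The period conjecture for MZVs holds if and only if every $\Q$-linear relation among MZVs has a $q$-analogue.
\end{cor}

\subsection{A model without correction terms}

\begin{cor}
There are series $\widetilde\zeta_q(\kk)\in\zeta_q(\kk)+\cN_{\wt(\kk)}$, indexed by the admissible indices, whose polynomial relations over $\Q$ are exactly those of the $\zm(\kk)$.
\end{cor}

\begin{proof}
By \cite{Br1}, $\cH$ is a polynomial ring on homogeneous generators. Lift the image of each generator of weight $k$ from $\cZ_k/\cN_k$ to $\cZ_k$. This defines a homomorphism $s:\cH\to\Q[[q]]$ with $s(\zm(\kk))\in\zeta_q(\kk)+\cN_{\wt(\kk)}$. It is injective by (c)$\Rightarrow$(a).
\end{proof}

\section{Generating function of $q$MZVs}\label{Gen}

\subsection{Algebraic setup}

Let $x,y,z_0$ be non-commuting variables of weight $1$, and put $z_k=x^{k-1}y$ for $k\geq1$. We identify an extended index with the word $z_\kk=z_{k_1}\cdots z_{k_l}$. Let $\fB=\bigoplus_k\fB_k$ be the $\Q$-span of these words, graded by weight. The null words span a subspace $\fN$, the words without $z_0$ span $\fH^1$, and the admissible words span $\fH^0$. We write $\langle\xi,w\rangle$ for the coefficient of the word $w$ in $\xi$, and extend this bilinearly.

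Define a linear map $g_q:\fB\to\Q[[q]]$ by
\[
g_q(z_\kk)=(1-q)^{-\wt(\kk)}Z_q(\kk)=\sum_{m_1>\cdots>m_l\geq1}\prod_{i=1}^l\Bigl(\frac{q^{m_i}}{1-q^{m_i}}\Bigr)^{k_i}.
\]
Let $\fI_k$ be the space of weight $k$ parts of the elements of $\fB_{\leq k}\cap\ker g_q$, and put $\fI=\bigoplus_k\fI_k$. Then $Z_q$ induces an isomorphism
\begin{equation}\label{Qdef}
Q:=\fB/(\fI+\fN)\ \cong\ \bigoplus_k\cZ_k/\cN_k .
\end{equation}

Let $*$ be the product with unit $1$ given by
\[
z_iu*z_jv=z_i(u*z_jv)+z_j(z_iu*v)+z_{i+j}(u*v),
\]
where the last term is omitted if $ij=0$. Multiplication of series shows that $g_q(u)g_q(v)$ is the image under $g_q$ of $u*v$ plus words of lower weight. Hence $\fI$ is an ideal for $*$. So is $\fN$, because the letter $z_0$ is never merged. Thus \eqref{Qdef} is an isomorphism of graded commutative algebras.

We shall use the duality of Takeyama and Zhao \cite{T1,Z2}: for $k_i\geq1$ and $n_i\geq0$,
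\begin{equation}\label{dual}
g_q(z_{k_1}z_0^{n_1}\cdots z_{k_l}z_0^{n_l})=g_q(z_{n_l+1}z_0^{k_l-1}\cdots z_{n_1+1}z_0^{k_1-1}).
\end{equation}
For instance, expanding $g_q(z_2)^2=g_q(z_1z_0)^2$ and applying \eqref{dual} gives \eqref{example}.

\begin{lem}\label{basic}
\begin{itemize}
\item[\rm(i)] For admissible $\kk$ of weight $k$ and $t\in\Q$, we have
$\zeta_q^t(\kk)\equiv{\sum_\pp}'\,t^{\dep(\kk)-\dep(\pp)}Z_q(\pp)$ modulo $\cN_k$.
\item[\rm(ii)] Negligible functions tend to $0$ as $q\to1^-$.
\end{itemize}
\end{lem}

\begin{proof}
(i) We have $1/[m]=f_1(m)+f_0(m)$, and $q^{(k-1)m}/[m]^k=f_k(m)+(1-q)f_{k-1}(m)$ for $k\geq2$. Since $k_1\geq2$, this proves the case $t=0$. The general case follows from the definition of $\zeta_q^t$.

(ii) For $0<q<1$ we have $f_1(m)\leq q^{m/2}/m$. Hence, for a non-empty extended index of depth $l$,
\[
Z_q(\kk)\leq\sum_{m\geq1}\frac{q^{m/2}}m\bigl(1+\log m+(1-q)m\bigr)^{l-1}=O(|\log(1-q)|^l).
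\]
Suppose that $k_i\geq2$ and $k_j=0$ with $i<j$. Sum over $m_j$ first and use $m_if_{k_i}(m_i)\leq f_1(m_i)$. This gives $Z_q(\kk)\leq(1-q)Z_q(\kk')$, where $\kk'$ is obtained by deleting $k_j$ and replacing $k_i$ by $1$.
\end{proof}

\subsection{The Drinfeld associator and the operators $\rho_T(\beta)$}

Let $F(u)$ be the solution of
\begin{equation}\label{KZ}
\frac{dF}{du}=\Bigl(\frac xu+\frac y{1-u}\Bigr)F
\end{equation}
on $\C\setminus((-\infty,0]\cup[1,\infty))$ with $F(u)\sim u^x$ at $0$. The Drinfeld associator $\Phi(x,y)$ is defined by $F(u)\sim(1-u)^{-y}\Phi$ at $1$. It is a real group-like series without linear terms, and $\langle\Phi,z_\kk\rangle=\zeta(\kk)$ for admissible $\kk$. Let $\Phi^{\mathfrak m}$ be the corresponding series with coefficients in $\cH$.

Group-like series without linear terms form a group under Ihara's product
\[
\beta\circ\beta'=\beta'(\beta x\beta^{-1},y)\,\beta .
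\]
Comparing the terms of degree one in $y$, we see that $\langle\beta,x^{n-1}y\rangle$ is additive for this product.

Let $\mathbb M$ be the set of images of $\Phi^{\mathfrak m}$ under the ring homomorphisms $\cH\to\C$, and put $\mathbb U=\{\beta\in\mathbb M\mid\langle\beta,xy\rangle=0\}$. Let $\delta_c$ denote multiplication by $c^k$ in weight $k$. It preserves $\mathbb M$ and $\mathbb U$. We need the following facts from \cite[\S5]{DG} and \cite[\S2]{Br1}.
\begin{itemize}
\item[(M1)] $(\mathbb U,\circ)$ is a pro-unipotent group. Its graded Lie algebra is generated by one element in each odd weight $\geq3$.
\item[(M2)] $\mathbb U\circ\Phi=\{\beta\in\mathbb M\mid\langle\beta,xy\rangle=\zeta(2)\}$, and a homogeneous element of $\cH$ that vanishes on this set is zero.
\end{itemize}

Fix an integer $K$. Let $\cA$ be the quotient of $\C\langle x,y,z_0\rangle$ by the words of weight $>K$, and put
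\[
\cM=\cA/(z_0\cA+\cA x).
\]
The words that neither begin with $z_0$ nor end with $x$ form a basis of $\cM$. In particular $\fB_{\leq K}\otimes\C\subset\cM$. Put
\[
A(u)=1+z_0+\sum_{k\geq1}z_k\Bigl(\frac u{1-u}\Bigr)^k=1+z_0+\frac u{1-u(1+x)}\,y .
\]
For $|q|<1$ our generating function is
\[
\Psi(q)=\sum_{\wt(\kk)\leq K}g_q(z_\kk)\,z_\kk=\lim_{n\to\infty}A(q^n)\cdots A(q^2)A(q)\ \in\cM .
\]

Put $\mu=2\pi i$. Let $\theta$ be the automorphism of $\cA$ with
\[
\theta(x)=e^{\mu x}-1,\qquad\theta(y)=e^{\mu x}(1-e^{-\mu y})e^{\mu z_0},\qquad\theta(z_0)=e^{\mu z_0}-1 .
\]
It induces a linear automorphism of $\cM$, and
\begin{equation}\label{thetaA}
\theta(A(u))=\Bigl\{1+\frac{ue^{\mu x}}{1-ue^{\mu x}}(1-e^{-\mu y})\Bigr\}e^{\mu z_0}.
\end{equation}

For a group-like $\beta(x,y)$ without linear terms and $T\in\C$, we put
\[
\Gamma_\beta(y)=\exp\sum_{n\geq2}\frac{(-y)^n}n\langle\beta,x^{n-1}y\rangle,\qquad
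\alpha_T(\beta)=e^{-Ty}\,\Gamma_\beta(y)\,\beta(-z_0,-y).
\]
Thus $\Gamma(1+y)=e^{-\gamma y}\Gamma_\Phi(y)$, where $\gamma$ is Euler's constant. With $\alpha=\alpha_T(\beta)$ we define
\[
\rho_T(\beta)\,\xi(x,y,z_0)=\alpha^{-1}\,\xi(\beta x\beta^{-1},\,y,\,\alpha z_0\alpha^{-1})\,\beta .
\]
This map preserves $z_0\cA$ and $\cA x$. It therefore induces a linear automorphism of $\cM$, which is polynomial in $T$. It is a two-sided version of the $\Gamma$-twisted action used in double shuffle theory (see \cite{EF}).

\begin{lem}\label{group}
We have
\[
\rho_T(\beta)\rho_{T'}(\beta')=\rho_{T+T'}(\beta\circ\beta'),\qquad
\delta_c\,\rho_0(\beta)\,\delta_c^{-1}=\rho_0(\delta_c\beta).
\]
\end{lem}

\begin{proof}
Write $\alpha'=\alpha_{T'}(\beta')$. The composite has the same shape as $\rho_T(\beta)$, with $\beta$ replaced by $\beta\circ\beta'$ and $\alpha$ replaced by $\alpha'(\alpha z_0\alpha^{-1},y)\alpha$. Since series in $y$ commute with $y$, the last element equals
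\[
e^{-(T+T')y}\,\Gamma_\beta(y)\Gamma_{\beta'}(y)\,(\beta\circ\beta')(-z_0,-y),
\]
and $\Gamma_\beta\Gamma_{\beta'}=\Gamma_{\beta\circ\beta'}$. The second formula follows from $\Gamma_{\delta_c\beta}(y)=\Gamma_\beta(cy)$.
\end{proof}

\subsection{Asymptotic formula for $\Psi(q)$}

Fix $\tau$ with $\operatorname{Im}\tau>0$. For a large integer $N$ we put
\begin{equation}\label{horo}
h=\frac{\mu}{N+\tau},\qquad q=e^{-h},\qquad p=e^{\mu\tau},\qquad T_N=\gamma-\log h,
\end{equation}
with the principal logarithm. Then $\operatorname{Re}h\asymp N^{-2}$, so $|q|<1$ and $q\to1$. The symbol $O^*(B)$ means $O(B(\log N)^C)$, where $C$ and the implied constant depend only on $K$ and $\tau$.

\begin{thm}\label{asym}
With the notation \eqref{horo}, we have
\[
\delta_h\Psi(q)=\rho_{T_N}(\Phi)\,\theta\,\Psi(p)+O^*(N^{-1/4})\qquad\text{in }\cM .
\]
\end{thm}

On words with all entries $\geq2$, the right-hand side is the Fourier expansion of multiple Eisenstein series, which Bachmann and Tasaka \cite{BT} related to Goncharov's coproduct. Here we also need the entries $0$ and $1$. The proof rests on two lemmas. Put
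\[
Y(s)=1+\sum_{k\geq1}z_ks^{-k}=1+(s-x)^{-1}y,\qquad\eta(m)=\frac h{e^{hm}-1}.
\]
The first lemma is a closed form for a generating function of multitangent functions (compare \cite{Bo}).

\begin{lem}\label{tangent}
Let $\operatorname{Im}s<0$, $v=e^{-\mu s}$ and $M=\Phi e^{\mu x}\Phi^{-1}$. The limit
\[
P(s)=\lim_{L\to\infty}L^{-y}\,Y(s+L)\cdots Y(s-L+1)Y(s-L)\,L^y
\]
exists, and
\[
P(s)e^{-\mu y/2}=\Gamma(1+y)^{-1}\Bigl\{1+\frac{vM}{1-vM}(1-e^{-\mu y})\Bigr\}\Gamma(1+y).
\]
If $\operatorname{Im}s$ is bounded away from $0$ and $L>2|s|+2$, the error at stage $L$ is $O((1+|s|)L^{-1}(\log L)^C)$.
\end{lem}

\begin{proof}
Passing from $L$ to $L+1$ multiplies the product on each side by $1+O((1+|s|)L^{-2}(\log L)^C)$. This gives the convergence and the error term.

We compute the limit in $\C\langle\langle x,y\rangle\rangle$. Continue $F_1=F\Phi^{-1}$ from the upper half-plane along $u=e^{i\vartheta}$, $0<\vartheta<2\pi$, and put
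\[
G(s)=i(s-x)\int_0^{2\pi}F_1(e^{i\vartheta})e^{-is\vartheta}\,d\vartheta .
\]
By \eqref{KZ}, we have $(u^{-s-1}-u^{-s})(u\frac d{du}-x)F_1=u^{-s}yF_1$. We integrate by parts. There are no boundary terms, and we obtain
\[
G(s+1)=\widetilde Y(s)G(s),\qquad\widetilde Y(s)=1+y(s-x)^{-1}.
\]
Up to analytic left factors equal to $1$ at the endpoint, $F_1$ is $e^{\pi iy/2}\vartheta^{-y}$ near $\vartheta=0$ and $e^{-\pi iy/2}(2\pi-\vartheta)^{-y}M$ near $\vartheta=2\pi$. An endpoint singularity $\vartheta^{-y}$, integrated against $e^{\mp iL\vartheta}$, contributes $\Gamma(1-y)(\pm iL)^{y-1}$. Therefore, up to $O(L^{-1}(\log L)^C)$ in each coefficient,
\begin{align*}
G(s+L)&=L^y\,\Gamma(1-y)\,(e^{\pi iy}-e^{-\pi iy}vM),\\
G(s-L)&=L^y\,\Gamma(1-y)\,(1-vM).
\end{align*}
Hence the limit formed with $\widetilde Y$ in place of $Y$ is
\[
\widetilde P(s)=e^{\pi iy}+2i\,\Gamma(1-y)\sin(\pi y)\,\frac{vM}{1-vM}\,\Gamma(1-y)^{-1}.
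\]
Since $yY=\widetilde Yy$, we have $yP=\widetilde Py$. Apply $\Gamma(1-y)\Gamma(1+y)\sin(\pi y)=\pi y$ on both sides of the fraction and cancel $y$ on the left. This gives
\[
P(s)=e^{\pi iy}+\Gamma(1+y)^{-1}\,\frac{vM}{1-vM}\,2i\sin(\pi y)\,\Gamma(1+y),
\]
which is the assertion.
\end{proof}

From now on we put $L=\lfloor N^{1/2}\rfloor$, $J=\lfloor(\log N)^2\rfloor$, $\Phi'=\Phi(-z_0,-y)$ and
\[
A_m=\delta_hA(q^m)=1+hz_0+\sum_{k\geq1}z_k\eta(m)^k .
\]

\begin{lem}\label{tail}
In $\cA/z_0\cA$ we have
\[
\lim_{n\to\infty}A_n\cdots A_{JN+L+1}=\Phi'^{-1}(hL)^{-y}+O^*(N^{-1/4}).
\]
\end{lem}

\begin{proof}
For $|u|\leq1$, let $E(u)$ be the limit of $\delta_h(A(q^nu)\cdots A(qu))$ in $\cA/z_0\cA$. We must evaluate it at $u_0=q^{JN+L}=e^{-h(L-J\tau)}$. We have
\[
1-u_0=hL\bigl(1+O^*(N^{-1/2})\bigr),\qquad|u_0|\leq e^{-cJ/N}
\]
with a constant $c>0$. Write $E(u)=\sum_{w,n}e_w(n)u^nw$. Since $E$ is bounded by a power of $N$ on the unit disc, so are all $e_w(n)$. Hence the terms with $n>N/2$ contribute $O(N^{-1})$ to $E(u_0)$.

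The equation $E(u)=E(qu)\,\delta_hA(qu)$ gives, for $n\geq1$ and $k\geq1$,
\[
e_{wz_0}(n)=\eta(n)e_w(n),\qquad
e_{wz_k}(n)=h^{k-1}\eta(n)\sum_{0\leq i<n}\binom{n-i-1}{k-1}e_w(i).
\]
Define $e^0_w(n)$ by the same recursion and initial values, with $\eta(n)$ replaced by $1/n$ and with $e^0_{wz_k}=0$ for $k\geq2$. For $1\leq n\leq N/2$ we have $\eta(n)=1/n+O(1/N)$ and $\eta(n+1)-\eta(n)=O(n^{-2})$. Induction on the depth of $w$ gives, in this range,
\begin{gather*}
e_w(n)=O^*(n^{-1}),\qquad e_w(n+1)-e_w(n)=O^*(n^{-2}),\\
e_w(n)=e_w^0(n)+O^*(N^{-1}).
\end{gather*}
The first two bounds hold for $e_w^0(n)$ for all $n$, with powers of $\log 2n$ in place of powers of $\log N$. By partial summation, the terms with $n>N^{3/4}$ contribute
\[
O^*(N^{-3/4}|1-u_0|^{-1})=O^*(N^{-1/4})
\]
both to $E(u_0)$ and to $E^0(u_0)$, where $E^0(u)=\sum e_w^0(n)u^nw$. The third bound then gives $E(u_0)=E^0(u_0)+O^*(N^{-1/4})$.

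Finally, $E^0(0)=1$ and $dE^0/du=E^0\cdot(z_0/u+y/(1-u))$. Hence $E^0$ is the class of $F(u)^{-1}$ with $(x,y)$ replaced by $(-z_0,-y)$. Its value at $u_0$ is $\Phi'^{-1}(1-u_0)^{-y}+O^*(|1-u_0|)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{asym}]
We divide the range $1\leq m\leq JN+L$ into the initial part $m\leq L$ and, for $1\leq j\leq J$, the \emph{arc} $(j-1)N+L<m<jN-L$ and the \emph{window} $|m-jN|\leq L$. The function $\eta$ has period $N+\tau$, so $\eta(jN+d)=\eta(d-j\tau)$. For $|d|\leq N/2$ this gives
\[
\eta(jN+d)=O((1+|d|)^{-1}),\qquad\eta'(jN+d)=O((1+|d|)^{-2}).
\]
The norms of the $A_m-1$ therefore have sum $O^*(1)$. Since $\cA$ is truncated at weight $K$, all partial products are $O^*(1)$. The same is true of the approximating factors used below. Consequently the errors in the factors add up, with a loss of $O^*(1)$.

\emph{The initial part.} Here $A_m=Y(m)+O(1/N)$. The regularization theorem of Ihara, Kaneko and Zagier \cite[Theorem 1]{IKZ}, written for generating series, says that $Y(L)\cdots Y(1)\equiv L^y\Gamma(1+y)^{-1}\Phi$ modulo $\cA x$, up to $O^*(1/L)$. Thus
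\begin{equation}\label{initial}
A_L\cdots A_1\equiv L^y\,\Gamma(1+y)^{-1}\Phi+O^*(N^{-1/2})\pmod{\cA x}.
\end{equation}

\emph{The windows.} Here $A_{jN+d}=Y(d-j\tau)+O(1/N)$. By Lemma~\ref{tangent}, the product over the $j$-th window is
\begin{equation}\label{window}
L^yP(-j\tau)L^{-y}+O^*(N^{-1/2}).
\end{equation}

\emph{The arcs.} Let $n>L$ be the distance from $m$ to $N\mathbb Z$. Then $A_m$ differs by $O(n^{-2})$ from the transport over $[m-1,m]$ of the equation
\[
\frac{dF}{dm}=(hz_0+\eta(m)y)F .
\]
In the variable $u=e^{-hm}$ this is \eqref{KZ} with $(x,y)$ replaced by $(-z_0,-y)$. Along the arc, $u$ turns clockwise around $0$. It starts at $1-u=hL$ and ends at $1-u=e^{-\pi i}hL$, up to factors $1+O^*(N^{-1/2})$. The solution asymptotic to $(1-u)^y$ is multiplied on the right by $\Phi'e^{\mu z_0}\Phi'^{-1}$ under this continuation. Hence the product over the arc is
\begin{equation}\label{arc}
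e^{-\mu y/2}(hL)^y\,\Phi'e^{\mu z_0}\Phi'^{-1}\,(hL)^{-y}+O^*(N^{-1/2}).
\end{equation}

Now put $\alpha=\alpha_{T_N}(\Phi)=h^y\Gamma(1+y)\Phi'$. Let $\kappa$ be the substitution $x\mapsto\Phi x\Phi^{-1}$, $y\mapsto y$, $z_0\mapsto\alpha z_0\alpha^{-1}$. By Lemma~\ref{tangent} and \eqref{thetaA}, the product of the main terms of \eqref{window} and \eqref{arc} is
\[
L^y\,\Gamma(1+y)^{-1}\cdot\kappa\theta(A(p^j))\cdot\Gamma(1+y)\,L^{-y}.
\]
We multiply these for $j=J,\ldots,1$, with \eqref{initial} on the right and the product of Lemma~\ref{tail} on the left. In $\cM$ this gives
\begin{align*}
\delta_h\Psi(q)&=\alpha^{-1}\,\kappa\theta\bigl(A(p^J)\cdots A(p)\bigr)\,\Phi+O^*(N^{-1/4})\\
&=\rho_{T_N}(\Phi)\,\theta\bigl(A(p^J)\cdots A(p)\bigr)+O^*(N^{-1/4}).
\end{align*}
The class of $A(p^J)\cdots A(p)$ in $\cM$ is $\Psi(p)+O(J^K|p|^J)$, and the theorem follows.
\end{proof}

\subsection{Motivic lift of the limit $q\to1$}

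Define a graded linear map $\lambda:\fB\to\cH[T]$ by
\begin{equation}\label{lambda}
\lambda(w)=\bigl\langle\Phi^{\mathfrak m}(-z_0,-y)^{-1}\,\Gamma_{\Phi^{\mathfrak m}}(y)^{-1}\,e^{Ty}\,\Phi^{\mathfrak m}(x,y),\ w\bigr\rangle .
\end{equation}
Its value at a point $\beta\in\mathbb M$ is $\langle\rho_T(\beta)1,w\rangle$. It is a motivic version of the regularized limits studied in \cite{BI,Bu}.

\begin{prop}\label{lift}
\begin{itemize}
\item[\rm(i)] We have $\lambda(z_\kk)=\zm(\kk)$ for admissible $\kk$, and $\lambda(\fH^1)=\cH[T]$.
\item[\rm(ii)] The map $\lambda$ vanishes on $\fI+\fN$.
\item[\rm(iii)] If $\sum_\kk r_\kk(q)Z_q(\kk)=0$ is a finite relation with $r_\kk\in\cO$, then $\sum_\kk r_\kk(1)z_\kk\in\fI$.
\end{itemize}
\end{prop}

We prepare two lemmas. Let $V\subset\cM$ be the complex span of the $\Psi(p)$ with $0<|p|<1$. Let $V_0$ be the orthogonal complement of $\fI_{\leq K}$ in $\fB_{\leq K}\otimes\C$. Since $g_q$ has rational Taylor coefficients, $V$ is the orthogonal complement of $\fB_{\leq K}\cap\ker g_q$ in the same space. Hence $V$ and $V_0$ are defined over $\Q$ and have the same dimension. The space $V_0$ is graded.

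\begin{lem}\label{comparison}
For every $T\in\C$ we have $\rho_T(\Phi)\,\theta\,V=V_0$.
\end{lem}

\begin{proof}
Let $w\in\fI_k$ with $k\leq K$, so that $g_q(w+w')=0$ for some $w'\in\fB_{\leq k-1}$. By Theorem~\ref{asym}, $\delta_h\Psi(q)=O^*(1)$. Hence
\[
\langle\delta_h\Psi(q),w\rangle=-h^kg_q(w')=O^*(1/N).
\]
By the same theorem, the polynomial $T\mapsto\langle\rho_T(\Phi)\theta\Psi(p),w\rangle$ tends to $0$ along $T_N$. Since $|T_N|\to\infty$, it is the zero polynomial. The same argument applies to the basis words of $\cM$ outside $\fB$, which do not occur in $\Psi(q)$. This proves $\rho_T(\Phi)\theta V\subset V_0$, and the dimensions agree.
\end{proof}

\begin{lem}\label{stable}
For every $\beta\in\mathbb U$ we have $\rho_0(\beta)V_0=V_0$.
\end{lem}

\begin{proof}
The complex conjugate of $\theta$ is $\delta_{-1}\theta$, and $\Phi$ is real. Conjugating Lemma~\ref{comparison} gives $\rho_0(\Phi)\delta_{-1}\theta V=V_0$. Apply $\delta_{-1}$, which preserves $V_0$. By Lemma~\ref{group},
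\[
\rho_0(\Phi^-)\,\theta\,V=V_0,\qquad\Phi^-=\Phi(-x,-y).
\]
By (M2) there is $\sigma\in\mathbb U$ with $\sigma\circ\Phi^-=\Phi$. (This is Brown's single-valued associator \cite{Br2}.) Lemmas \ref{group} and \ref{comparison} give $\rho_0(\sigma)V_0=V_0$. By additivity,
\[
\langle\sigma,x^{n-1}y\rangle=2\zeta(n)\neq0\qquad(n=3,5,7,\ldots).
\]

The stabilizer of $V_0$ is a closed algebraic subgroup of the pro-unipotent group $\mathbb U$, so its Lie algebra contains $\log\sigma$. The stabilizer is preserved by all $\delta_c$ with $c\neq0$. Hence its Lie algebra contains every homogeneous component of $\log\sigma$.

The differential of the additive character $\langle\,\cdot\,,x^{n-1}y\rangle$ vanishes on brackets. For odd $n\geq3$ it takes the value $2\zeta(n)$ on the component of weight $n$. So this component is non-zero in the abelianization. By (M1) these components generate the Lie algebra of $\mathbb U$, and the stabilizer is all of $\mathbb U$.
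\end{proof}

\begin{proof}[Proof of Proposition \ref{lift}]
(i) A non-empty admissible word begins with $x$, so only the last factor in \eqref{lambda} contributes to it. For admissible $\kk$, the polynomial $\lambda(y^jz_\kk)$ has leading term $\zm(\kk)T^j/j!$. This gives the surjectivity.

(ii) In a null word some $x$ precedes some $z_0$. No such word occurs in the series in \eqref{lambda}, so $\lambda(\fN)=0$.

Let $w\in\fI_k$ and take $K\geq k$. We have $1=\lim_{p\to0}\Psi(p)\in V$, and so $\rho_T(\Phi)1\in V_0$ by Lemma~\ref{comparison}. Lemmas \ref{group} and \ref{stable} give $\rho_T(\beta\circ\Phi)1\in V_0$ for all $\beta\in\mathbb U$ and $T\in\C$. Thus the coefficient of each power of $T$ in $\lambda(w)$ is a homogeneous element of $\cH$ that vanishes on $\mathbb U\circ\Phi$. It is zero by (M2).

(iii) Put $w=\sum r_\kk(1)z_\kk$, and take $K$ at least as large as every weight that occurs. At the points \eqref{horo} we have $r_\kk(q)=r_\kk(1)+O(1/N)$ and $1-q=h(1+O(1/N))$. Hence $\langle\delta_h\Psi(q),w\rangle=O^*(1/N)$. As in the proof of Lemma~\ref{comparison}, $w$ is orthogonal to all $\rho_T(\Phi)\theta\Psi(p)$. These span $V_0$ by that lemma, so $w\in\fI$.
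\end{proof}

\begin{rmk}\label{needed}
Since $\Psi(p)=1+py+O(p^2)$, we have $y\in V$. The part of $\rho_0(\Phi)\theta(y)$ of degree one in $y$ is the class of $\mu e^{\mu x}ye^{\mu z_0}$. Hence $z_3z_0\notin\fI$ by Lemma~\ref{comparison}. By \eqref{example} we have $\zeta_q(4)-4\zeta_q(3,1)\equiv-2Z_q(3,0)$ modulo $(1-q)\cZ_3$. Proposition~\ref{lift}(iii) now shows that $\zeta(4)=4\zeta(3,1)$ is not the termwise limit of an $\cO$-linear relation among $t$-$q$MZVs alone.
\end{rmk}

\section{$q$-multiple polylogarithms with a moving pole}\label{Diff}

Let $\mathfrak t_4$ be the Lie algebra over $\Q$ with generators $t_{ij}=t_{ji}$ ($1\leq i\neq j\leq4$) and relations $[t_{ij},t_{kl}]=0$ and $[t_{ij},t_{ik}+t_{jk}]=0$ for distinct $i,j,k,l$. Let $\mathfrak p_k$ be the space of homogeneous Lie polynomials $f$ of degree $k$ in two variables that satisfy the pentagon equation
\begin{multline}\label{pentagon}
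f(t_{12},t_{23}+t_{24})+f(t_{13}+t_{23},t_{34})\\
=f(t_{12},t_{23})+f(t_{12}+t_{13},t_{24}+t_{34})+f(t_{23},t_{34}).
\end{multline}
Write $Q_+$ for the part of positive weight of the algebra $Q$ in \eqref{Qdef}.

\begin{prop}\label{upper}
The weight $k$ part of $Q_+/Q_+^2$ has dimension at most $1$ for $k=1,2$, and at most $\dim\mathfrak p_k$ for $k\geq3$.
\end{prop}

We need two lemmas. The first is an exact identity of $q$-series, and the second attaches Lie polynomials to linear forms on $Q_+/Q_+^2$.

\subsection{Difference formula}

Consider the words $w=e_1\cdots e_n$ in three letters $a,b,c$ that do not begin with $a$. We put
\[
\omega_a(m)=1,\qquad\omega_b(m)=\frac{q^m}{1-q^m},\qquad\omega_c(m)=\frac{zq^m}{1-zq^m},
\]
and define, linearly in $w$,
\[
Li_w(z)=\sum_{m_1>\cdots>m_n\geq1}\omega_{e_1}(m_1)\cdots\omega_{e_n}(m_n).
\]
We also use two variants of this sum.
\begin{itemize}
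\item In $Li^+_w(z)$ we allow $m_i=m_{i+1}$ whenever $e_i\neq c=e_{i+1}$.
\item In $Li^-_w(z)$ we allow $m_i=m_{i+1}$ whenever $e_i=c\neq e_{i+1}$, and we allow $m_n=0$ if $e_n=c$.
\end{itemize}
Shifting by $1$ the variables attached to the letter $c$ gives
\begin{equation}\label{shift}
Li^+_w(z)=Li^-_w(qz).
\end{equation}

With $s=z/(1-z)$ we have
\[
\omega_a\omega_c=\omega_c,\qquad\omega_b\omega_c=s(\omega_b-\omega_c)-\omega_c,\qquad\omega_c(0)=s .
\]
Hence $Li^\pm_w(z)=Li_{C^\pm(s)w}(z)$ for $z\neq1$. Here $C^\pm(s)w$ is the sum over all ways of performing a subset of the following replacements in $w$, whose positions never overlap:
\begin{align*}
C^+(s):&\quad ac\to c,\quad bc\to s(b-c)-c;\\
C^-(s):&\quad ca\to c,\quad cb\to s(b-c)-c,\quad\text{a final }c\to s .
\end{align*}
Each replacement lowers the length by one. So both operators are unipotent, and we may write
\[
C^+(s)^{-1}C^-(s)=1+D_0+sD_1+s^2D_2+\cdots .
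\]
The list of replacements shows the following.
\begin{itemize}
\item[(D1)] $D_j$ lowers the length by at least $\max(j,1)$.
\item[(D2)] Every word occurring in the image of $D_0$ contains $c$.
\item[(D3)] For $j\geq1$, the part of $D_j$ that lowers the length by exactly $j$ preserves the number of letters $a$.
\end{itemize}
Put $D_\kk=D_{k_1}\cdots D_{k_l}$. Let $\pi_0$ and $\pi_1$ be the substitutions $a\mapsto z_0$, $b\mapsto z_1$, with $\pi_0(c)=0$ and $\pi_1(c)=z_1$.

\begin{lem}\label{confluence}
We have $Li_w^+(1)=\sum_\kk g_q(z_\kk)\,g_q(\pi_0D_\kk w)$, where $\kk$ runs over the extended indices.
\end{lem}

\begin{proof}
By \eqref{shift}, we have $Li_w^+(q^{m-1})=Li^+_{w'}(q^m)$ with
\[
w'=w+\sum_{j\geq0}\Bigl(\frac{q^m}{1-q^m}\Bigr)^jD_jw .
\]
Applying this for $m=1,\ldots,n$ gives
\[
Li^+_w(1)=\sum_{l\geq0}\ \sum_{k_1,\ldots,k_l\geq0}\ \sum_{n\geq m_1>\cdots>m_l\geq1}\ \prod_{i=1}^l\Bigl(\frac{q^{m_i}}{1-q^{m_i}}\Bigr)^{k_i}Li^+_{D_\kk w}(q^n).
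\]
The sum is finite by (D1). Let $n\to\infty$ in $\Q[[q]]$. The terms with $k_1=0$ are divisible by $q^n$ by (D2). In the other terms, $Li^+_v(q^n)$ tends to $g_q(\pi_0v)$.
\end{proof}

\subsection{Relation with the pentagon equation}

\begin{lem}\label{Lie}
Let $k\geq2$. Let $\psi$ be a linear form on $\fB_k$ that vanishes on $\fI_k$, on $\fN_k$, and on all products $u*v$ of non-empty words. Then there is a Lie polynomial $\varphi(z_0,z_1)$ of degree $k$, depending linearly on $\psi$, such that $\psi(w)=\langle\varphi,w\rangle$ for every word $w\in\fB_k$ containing $z_0$. If $\varphi=0$, then $\psi=0$.
\end{lem}

\begin{proof}
Let $\mathfrak C$ be spanned by $1$ and the words in $z_0,z_1$ that begin with $z_1$ and end with $z_0$. On $\mathfrak C$, the product $*$ agrees with the shuffle product modulo $\fN$. The shuffle algebra on $z_0,z_1$ is the polynomial ring $\mathfrak C[z_0,z_1]$. Extend $\psi|_{\mathfrak C_k}$ by zero on the ideal generated by $z_0$ and $z_1$. The extension vanishes on all proper shuffles. By Ree's theorem it is given by a Lie polynomial $\varphi$.

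Both $\psi$ and $\langle\varphi,\cdot\,\rangle$ vanish on null words. A word containing $z_0$ that is not null has the form $uv$, with $1\neq u\in\mathfrak C$ and $v\in\fH^1$. If $v\neq1$, both forms vanish on $u*v$. Moreover $u*v-uv$ is a combination of null words and of words $u'v'$ of the same form with $v'$ shorter than $v$. Induction on the depth of $v$ gives $\psi(uv)=\langle\varphi,uv\rangle$.

Suppose that $\varphi=0$. Then $\psi$ vanishes on the words containing $z_0$, and hence on $\fH^0_k$ by \eqref{dual}. It also vanishes on $\fH^1_k=\fH^0_k+z_1*\fH^1_{k-1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{upper}]
The case $k=1$ is clear, and the case $k=2$ follows from Lemma~\ref{Lie}. Let $k\geq3$, and let $\psi$ and $\varphi$ be as in that lemma. It suffices to show that $f(x,y)=\varphi(x,-y)$ satisfies \eqref{pentagon}.

\medskip\noindent{\bf Step 1.}
Let $w$ be a word of length $k$ that ends with $a$ and does not begin with $a$. In $Li_w^+(1)$, a coincidence at a pair $ac$ lowers the weight. A coincidence at a pair $bc$ produces a letter $z_2$ to the left of the final $z_0$. Hence $Li_w^+(1)$ is the image under $g_q$ of $\pi_1w$ plus null words and words of lower weight.

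Take the weight $k$ part of the relation in Lemma~\ref{confluence} and apply $\psi$. By (D1), and since $\psi$ vanishes on products,
\[
\psi(\pi_1w)-\psi(\pi_0w)=\sum_{\wt(\kk)=k}\psi(z_\kk)\,D_\kk w ,
\]
where each $D_\kk w$ is a scalar. By (D3), only indices containing $0$ contribute. So we may replace $\psi$ by $\langle\varphi,\cdot\,\rangle$ throughout. By (D2), we may also include the sequences that begin with $0$. This gives
\begin{equation}\label{linear}
\langle\varphi(a,b+c)-\varphi(a,b),w\rangle=\varphi(\partial_0,\partial_1)\,w ,
\end{equation}
where $\partial_j$ is the part of $D_j$ that lowers the length by one. Explicitly, $\partial_j$ is the sum over all single replacements
\begin{align*}
\partial_0:&\quad ca\to c,\quad ac\to-c,\quad cb\to-c,\quad bc\to c;\\
\partial_1:&\quad cb\to b-c,\quad bc\to c-b,\quad\text{a final }c\to1 .
\end{align*}

\medskip\noindent{\bf Step 2.}
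Form the semidirect product of free Lie algebras $\mathfrak L=\Lie(a,b,c)\rtimes\Lie(X,Y)$, in which
\begin{gather*}
[a,X]=[b,X]=0,\qquad[c,X]=[c,a-b],\\
[a,Y]=0,\qquad[b,Y]=[c,b],\qquad[c,Y]=[b,c].
\end{gather*}
It acts on $\Q\langle a,b,c\rangle$ from the right: $a,b,c$ act by right multiplication, and $X,Y$ act by the derivations $[\,\cdot\,,X]$ and $[\,\cdot\,,Y]$. The transposes of $\partial_0$ and $\partial_1$ are the actions of $X$ and $Y+c$. So the right-hand side of \eqref{linear} is $\langle1\cdot\varphi(X,Y+c),w\rangle$.

The difference $\varphi(X,Y+c)-\varphi(X,Y)$ lies in $\Lie(a,b,c)$, and $1\cdot\varphi(X,Y)=0$. Hence \eqref{linear} says that
\[
\Pi=\varphi(a,b+c)+\varphi(X,Y)-\varphi(a,b)-\varphi(X,Y+c)\ \in\Lie(a,b,c)
\]
has coefficient $0$ at every word that ends with $a$ and does not begin with $a$.

We claim that $\Pi\in\Lie(b,c)$. Otherwise take a non-zero component of positive degree in $a$, and order the letters by $a<b<c$. The smallest word of this component is a Lyndon word. It therefore begins with $a$ and does not end with $a$. The reversed word has the same coefficient up to sign, which is a contradiction.

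\medskip\noindent{\bf Step 3.}
The relations of $\mathfrak t_4$ show that
\[
a\mapsto t_{12},\quad b\mapsto-t_{23},\quad c\mapsto-t_{24},\quad X\mapsto t_{12}+t_{13}+t_{23},\quad Y\mapsto-t_{34}
\]
defines a homomorphism $\mathfrak L\to\mathfrak t_4$. The element $t_{12}$ commutes with $t_{13}+t_{23}$ and $t_{34}$. The element $t_{23}$ commutes with $t_{12}+t_{13}$ and $t_{24}+t_{34}$. Hence the image of $\Pi$ is
\[
f(t_{12},t_{23}+t_{24})+f(t_{13}+t_{23},t_{34})-f(t_{12},t_{23})-f(t_{12}+t_{13},t_{24}+t_{34}).
\]
By Step 2 this is a Lie polynomial in $t_{23}$ and $t_{24}$. It is therefore fixed by the endomorphism of $\mathfrak t_4$ that sends every $t_{1j}$ to $0$ and fixes the other generators. That endomorphism sends the displayed expression to $f(t_{23},t_{34})$. This proves \eqref{pentagon}.
\end{proof}

\section{Proof of main theorem}\label{Proof}

Besides Propositions \ref{lift} and \ref{upper}, we use three known theorems.
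\begin{itemize}
\item For $k\geq3$, the space $\mathfrak p_k$ is the weight $k$ part of the Grothendieck--Teichm\"uller Lie algebra $\mathfrak{grt}_1$ (Furusho \cite{F1}).
\item The graded Lie algebra $\mathfrak{grt}_1$ is free on one generator in each odd weight $\geq3$. This is the Deligne--Drinfeld conjecture, proved in \cite{OAI}; see also Willwacher \cite{Wi} and Hirose \cite{H2}.
\item We have $\dim\cH_k=d_k$ (Brown \cite{Br1}).
\end{itemize}

\subsection{The isomorphism}

By Proposition~\ref{upper}, the Hilbert series of the commutative algebra $Q$ is bounded coefficientwise by
\[
\frac1{(1-X)(1-X^2)}\prod_{k\geq3}(1-X^k)^{-\dim\mathfrak p_k}.
\]
By the first two theorems above and the Poincar\'e--Birkhoff--Witt theorem, this series equals
\[
\frac1{(1-X)(1-X^2)(1-X^3-X^5-\cdots)}=\frac1{(1-X)(1-X^2-X^3)},
\]
which is the Hilbert series of $\cH[T]$. On the other hand, Proposition~\ref{lift}(i) and (ii) show that $\lambda$ induces a graded surjection $Q\to\cH[T]$. This surjection is therefore bijective, that is,
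\begin{equation}\label{kernel}
\ker\lambda=\fI+\fN .
\end{equation}

In particular $\zm(\kk)\mapsto z_\kk$ is a well-defined linear map $\cH\to Q$. It is multiplicative, because motivic MZVs satisfy the harmonic product formula (see for example \cite{F2}). Extend it to $\cH[T]$ by $T\mapsto z_1$. The image is that of $\fH^1=\fH^0[z_1]$, which is all of $Q$ by Proposition~\ref{lift}(i) and \eqref{kernel}. Since the Hilbert series agree, we obtain an isomorphism of algebras $\cH[T]\cong Q$. By \eqref{Qdef} and Lemma~\ref{basic}(i), it is the isomorphism of the main theorem.

\subsection{The equivalence}

Put
\[
v=\sum_\kk c_\kk{\sum_\pp}'\,t^{\dep(\kk)-\dep(\pp)}z_\pp\ \in\fH^0 ,
\]
so that $\lambda(v)=\sum_\kk c_\kk\zmt(\kk)$.

Assume (a). By \eqref{kernel}, every homogeneous part of $v$ lies in $\fI+\fN$. Then (b) follows from \eqref{Qdef} and Lemma~\ref{basic}(i). The implication (b)$\Rightarrow$(c) is immediate.

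Assume (c). By Lemma~\ref{basic}(i) and the definition of a negligible function, there is a finite relation $\sum_\kk r_\kk(q)Z_q(\kk)=0$ over extended indices with $r_\kk\in\cO$ and
\[
\sum_\kk r_\kk(1)z_\kk\in v+\fN .
\]
Proposition~\ref{lift}(iii) gives $v\in\fI+\fN$, and Proposition~\ref{lift}(ii) gives $\lambda(v)=0$. This is (a), and the main theorem is proved. \qed

\begin{thebibliography}{OAI}

\bibitem[BB]{BB} H. Bachmann and A. Burmester, \emph{A coproduct for multiple Eisenstein series}, arXiv:2612.10662.

\bibitem[BI]{BI} H. Bachmann and J.-W. van Ittersum, \emph{Partitions, multiple zeta values and the $q$-bracket}, Selecta Math. {\bf30} (2024).

\bibitem[BIM]{BIM} H. Bachmann, J.-W. van Ittersum and N. Matthes, \emph{Formal multiple Eisenstein series and their derivations}, arXiv:2312.04124.

\bibitem[BK]{BK} H. Bachmann and H. Kanno, \emph{The $\mathfrak{sl}_2$-algebra structure of multiple Eisenstein series}, arXiv:2609.03777.

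\bibitem[BT]{BT} H. Bachmann and K. Tasaka, \emph{The double shuffle relations for multiple Eisenstein series}, Nagoya Math. J. {\bf230} (2018).

\bibitem[Bo]{Bo} O. Bouillot, \emph{The algebra of multitangent functions}, J. Algebra {\bf410} (2014).

\bibitem[B]{B} D. M. Bradley, \emph{Multiple $q$-zeta values}, J. Algebra {\bf283} (2005).

\bibitem[Br1]{Br1} F. Brown, \emph{Mixed Tate motives over $\mathbb Z$}, Ann. of Math. {\bf175} (2012).

\bibitem[Br2]{Br2} F. Brown, \emph{Single-valued motivic periods and multiple zeta values}, Forum Math. Sigma {\bf2} (2014).

\bibitem[Bu]{Bu} A. Burmester, \emph{A generalization of formal multiple zeta values related to multiple Eisenstein series and multiple $q$-zeta values}, arXiv:2307.02370.

\bibitem[DG]{DG} P. Deligne and A. B. Goncharov, \emph{Groupes fondamentaux motiviques de Tate mixte}, Ann. Sci. \'Ecole Norm. Sup. {\bf38} (2005).

\bibitem[EF]{EF} B. Enriquez and H. Furusho, \emph{The Betti side of the double shuffle theory. I. The harmonic coproducts}, Selecta Math. {\bf27} (2021).

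\bibitem[F1]{F1} H. Furusho, \emph{Pentagon and hexagon equations}, Ann. of Math. {\bf171} (2010).

\bibitem[F2]{F2} H. Furusho, \emph{Double shuffle relation for associators}, Ann. of Math. {\bf174} (2011).

\bibitem[F3]{F3} H. Furusho, \emph{The pentagon equation and the confluence relations}, Amer. J. Math. {\bf144} (2022).

\bibitem[H1]{H1} M. Hirose, \emph{Confluence relations for $q$-analogues of multiple zeta values}, arXiv:2609.01458.

\bibitem[H2]{H2} M. Hirose, \emph{Confluence relations, Hoffman basis over $\mathbb Z_{(2)}$, and the Deligne--Drinfeld conjecture}, arXiv:2610.23719.

\bibitem[HS]{HS} M. Hirose and N. Sato, \emph{Iterated integrals on $\mathbb P^1\setminus\{0,1,\infty,z\}$ and a class of relations among multiple zeta values}, Adv. Math. {\bf348} (2019).

\bibitem[IKZ]{IKZ} K. Ihara, M. Kaneko and D. Zagier, \emph{Derivation and double shuffle relations for multiple zeta values}, Compos. Math. {\bf142} (2006).

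\bibitem[LW]{LW} Z. Li and N. Wakabayashi, \emph{Sum of interpolated multiple $q$-zeta values}, arXiv preprint (October 2017).

\bibitem[OZ]{OZ} Y. Ohno and D. Zagier, \emph{Multiple zeta values of fixed weight, depth, and height}, Indag. Math. {\bf12} (2001).

\bibitem[OT]{OT} J. Okuda and Y. Takeyama, \emph{On relations for the multiple $q$-zeta values}, Ramanujan J. {\bf14} (2007).

\bibitem[OAI]{OAI} OpenAI, \emph{The Deligne--Drinfeld conjecture}, preprint (September 2026), github.com/openai/math.

\bibitem[T1]{T1} Y. Takeyama, \emph{The algebra of a $q$-analogue of multiple harmonic series}, SIGMA {\bf9} (2013).

\bibitem[T2]{T2} Y. Takeyama, \emph{A $q$-analogue of symmetric multiple zeta value}, Ramanujan J. {\bf63} (2024).

\bibitem[W]{W} N. Wakabayashi, \emph{Interpolation of $q$-analogue of multiple zeta and zeta-star values}, J. Number Theory {\bf174} (2017).

\bibitem[Wi]{Wi} T. Willwacher, \emph{The Deligne--Drinfeld conjecture after OpenAI}, arXiv:2610.15592.

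\bibitem[Y]{Y} S. Yamamoto, \emph{Interpolation of multiple zeta and zeta-star values}, J. Algebra {\bf385} (2013).

\bibitem[Z1]{Z1} J. Zhao, \emph{Multiple $q$-zeta functions and multiple $q$-polylogarithms}, Ramanujan J. {\bf14} (2007).

\bibitem[Z2]{Z2} J. Zhao, \emph{Uniform approach to double shuffle and duality relations of various $q$-analogs of multiple zeta values via Rota--Baxter algebras}, arXiv:1412.8044.

\end{thebibliography}

\end{document}
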